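\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tD}{\mathsf{D}}
\newcommand{\tG}{\mathsf{G}}
\newcommand{\tS}{\mathsf{S}}

\title[Optimal pathwidth bounds for tours]{Optimal pathwidth bounds for directed Hamiltonian cycles and travelling salesman tours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal base of the exponential dependence on pathwidth for three tour problems. It is $2+2\sqrt2$ for directed Hamiltonian cycles, $2+\sqrt2$ for the travelling salesman problem in a graph, and $3+\sqrt2$ for its subset version. Lowering any of these bases would refute the primal pathwidth SETH. The algorithms discard the free summands of a representation of the Klein four-group. As applications, we treat longest paths, routing with required edges, and the parity of the number of directed Hamiltonian cycles.
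\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a directed or undirected graph with $n$ vertices and with edge costs in $\{1,\dots,W\}$. Suppose that $G$ comes with a path decomposition of width $p$, where directions are ignored. We consider three problems.
\begin{itemize}
\item[$(\tD)$] \emph{Directed Hamiltonian Cycle.} The graph is directed. Decide whether it has a Hamiltonian cycle, and if so, find the least cost of one.
\item[$(\tG)$] \emph{Graph TSP.} The graph is undirected. Find the least cost of a closed walk that visits every vertex.
\item[$(\tS)$] \emph{Subset TSP.} The graph is undirected and a set $T$ of terminals is given. Find the least cost of a closed walk that visits every terminal.
\end{itemize}
Each of them can be solved in time $\gamma^p(nW)^{O(1)}$ for some constant $\gamma$, which we call the \emph{base} of the algorithm. The work of Lokshtanov, Marx and Saurabh \cite{LMS} on optimal bases leads to the following question.

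\begin{problem}\label{prob}
What is the infimum of the possible bases for $(\tD)$, $(\tG)$ and $(\tS)$?
\end{problem}

The Cut\&Count technique of Cygan, Nederlof, Pilipczuk, Pilipczuk, van Rooij and Wojtaszczyk \cite{CC} gives randomized algorithms with base $6$ for $(\tD)$ and base $4$ for $(\tG)$. Applied to $(\tS)$, it gives base $5$. These algorithms also work on tree decompositions. For several other connectivity problems, \cite{CC} contains matching lower bounds, but not for these.

For Hamiltonian cycles in undirected graphs the answer is known. Cygan, Kratsch and Nederlof \cite{CKN} obtained the base $2+\sqrt2$ from the rank modulo $2$ of the matchings connectivity matrix, and showed that the strong exponential time hypothesis (SETH) excludes a smaller one. For counting such cycles, the base $6$ of Bodlaender et al.\ \cite{BCKN} was matched by Curticapean, Lindzey and Nederlof \cite{CLN}. For cutwidth, see Bojikian, Chekan and Kratsch \cite{BCK}. To our knowledge, the Cut\&Count bases had not been improved for $(\tD)$, $(\tG)$ or $(\tS)$, and the best lower bound in each case was the value $2+\sqrt2$ inherited from \cite{CKN}.

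Subexponential algorithms for Hamiltonicity in terms of $n$ have recently been announced \cite{After}, so we do not rest our lower bounds on SETH. We use the \emph{primal pathwidth SETH} of Lampis \cite{Lampis}. It asserts that for no $\delta>0$ can the satisfiability of a $3$-CNF formula $\varphi$ be decided in time $(2-\delta)^p|\varphi|^{O(1)}$, given a path decomposition of width $p$ of its primal graph.

In this article we answer Problem \ref{prob}. Put
\[
\gamma_{\tD}=2+2\sqrt2\approx4.83,\qquad \gamma_{\tG}=2+\sqrt2\approx3.41,\qquad \gamma_{\tS}=3+\sqrt2\approx4.41 .
\]
The following statement collects Theorems \ref{thm:Dupper}, \ref{thm:Dlower}, \ref{thm:Uupper} and \ref{thm:Ulower}.

\begin{theorem}\label{thm:main}
Let $X\in\{\tD,\tG,\tS\}$.
\begin{enumerate}
\item Problem $(X)$ has a randomized algorithm with running time
\[
\gamma_X^{\,p}\,2^{O(\sqrt p)}\,(nW)^{O(1)}.
\]
\item Suppose that for some $\varepsilon>0$, problem $(X)$ with $W\le2$ can be solved in time $(\gamma_X-\varepsilon)^pn^{O(1)}$. Then for some $\delta>0$, the satisfiability of $3$-CNF formulas can be decided in time $(2-\delta)^p|\varphi|^{O(1)}$.
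\end{enumerate}
\end{theorem}

Our algorithms never report a solution that does not exist, and they find the optimal cost with probability at least $1/2$. The reduction in (2) is deterministic. So we obtain

\begin{corollary}
If the primal pathwidth SETH holds for randomized algorithms, then the answers to Problem \ref{prob} are $2+2\sqrt2$, $2+\sqrt2$ and $3+\sqrt2$. \qed
\end{corollary}

The theorem concerns path decompositions only. We do not obtain these bases for tree decompositions.

We now outline the proof. We work in characteristic $2$ and regard each edge of a partial solution as a wire, that is, as the tensor $x\otimes y+y\otimes x$ in the tensor square of a plane $V$. Joining two wires gives a wire, and closing a wire into a loop gives $2=0$. This is the Cut\&Count cancellation, and it costs a factor $2$ for each open end of a wire. All of these operations commute with an action of the Klein four-group $U$ on $V$. The final answer lies in $V\otimes V$, which is annihilated by the norm element of $U$. It follows that free $U$-summands can be dropped at any stage of the computation. Since
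\[
V\otimes V\otimes V\cong V\oplus V\oplus(\text{a free module}),
\]
the factor $2$ for an open end is replaced by its square root. The growth of non-projective parts of tensor powers was studied by Benson and Symonds \cite{BS}. Here it gives another explanation of the rank $2^{k/2-1}$ found in \cite{CKN}, in a form that applies to any local rule for joining wires.

In a directed graph, a vertex has two states with no open end and two states with one, which gives $2+2\sqrt2$. A closed walk may visit a vertex many times. But splitting off edges shows that a vertex needs only one open end when its current degree is odd, and two when it is even. This gives $\sqrt2+2$, and optional vertices contribute one more state.

For the lower bounds we follow the scheme of \cite{LMS,CKN}, in which blocks of an assignment are transmitted across small separators. We construct, for each problem, about $\gamma_X^b$ partial solutions on $b$ vertices, each of which can be completed by exactly one of a list of partners. A single reduction then serves for all three problems.

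\section{Notations and preliminaries}\label{sec:prelim}

Throughout, $\K$ is a finite field containing $\F_4$, and $R$ is a commutative $\K$-algebra. Let $U$ be the additive group of $\F_4$. It acts trivially on $R$. It acts on the space $V=\K x\oplus\K y$ by
\[
t\cdot x=x,\qquad t\cdot y=y+tx\qquad(t\in U).
\]
The bilinear form with $\langle x,y\rangle=\langle y,x\rangle=1$ and $\langle x,x\rangle=\langle y,y\rangle=0$ is $U$-invariant, and so is the tensor
\[
\omega=x\otimes y+y\otimes x\in V\otimes V.
\]
A copy of $\omega$ is called a \emph{wire}, and its two tensor factors are its \emph{ends}. To \emph{join} two ends is to contract them by $\langle\,,\rangle$.

\begin{lemma}\label{lem:wires}
Take finitely many wires, and join all but two of their ends in pairs. The resulting tensor is $\omega$ if the wires form a single path, and is $0$ otherwise.
\end{lemma}
\begin{proof}
Joining the middle two ends of $\omega\otimes\omega$ gives $\omega$. Joining the two ends of $\omega$ gives $2=0$. If the wires do not form a single path, then some of them form a closed loop.
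\end{proof}

Let $N\in\K U$ be the sum of the four elements of $U$. We use two standard facts. The tensor product of a free $\K U$-module with any $\K U$-module is free, and every invariant element of a free module lies in the image of $N$. Moreover $\sum_{t\in\F_4}t^k$ equals $0$ for $k=0,1,2$ and $1$ for $k=3$. Hence
\begin{equation}\label{eq:norm}
NV=0,\qquad N(V\otimes V)=0,\qquad N(y\otimes y\otimes y)=x\otimes x\otimes x .
\end{equation}

\begin{lemma}\label{lem:core}
For every $j\ge0$ there are a $\K U$-module $C_j$ of dimension at most $2\cdot2^{j/2}$ and equivariant maps $\alpha_j\colon V^{\otimes j}\to C_j$, $\beta_j\colon C_j\to V^{\otimes j}$, such that $\alpha_j\beta_j=\id$ and $\ker\alpha_j$ is free. These maps have matrices over $\F_2$, computable in time $2^{O(j)}$.
\end{lemma}
\begin{proof}
For $j\le2$ take identity maps. Define $\iota_1,\iota_2\colon V\to V^{\otimes3}$ by $\iota_1(v)=\omega\otimes v$ and $\iota_2(v)=v\otimes\omega$. Let $\pi_1\colon V^{\otimes 3}\to V$ contract the last two factors, and let $\pi_2$ contract the first two. Then $\pi_i\iota_k$ is the identity if $i=k$ and zero otherwise. Thus
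\[
V^{\otimes3}=\iota_1V\oplus\iota_2V\oplus F,\qquad F=\ker\pi_1\cap\ker\pi_2,\qquad \dim F=4 .
\]
By \eqref{eq:norm}, there is $f\in F$ with $Nf\ne0$. We have $\K U\cong\K[a,b]/(a^2,b^2)$ with $N=ab$, so every nonzero ideal of $\K U$ contains $N$. The annihilator of $f$ is therefore zero, and $F\cong\K U$.

For $j\ge3$, apply this decomposition to the first three factors:
\[
V^{\otimes j}\cong V^{\otimes(j-2)}\oplus V^{\otimes(j-2)}\oplus\bigl(F\otimes V^{\otimes(j-3)}\bigr).
\]
The last summand is free. Put $C_j=C_{j-2}\oplus C_{j-2}$, and use $\alpha_{j-2}$ and $\beta_{j-2}$ on the first two summands.
\end{proof}

Now fix a module of the form $A=\bigoplus_{s}V^{\otimes d_s}$, with finitely many summands, and put
\[
\gamma(A)=\sum_s2^{d_s/2}.
\]
Let $G$ be a loopless multigraph with a path decomposition. Assign each edge to a bag containing both its ends, and number the edges $e_1,\dots,e_m$ in the order of these bags. An \emph{$A$-circuit} on $G$ consists of the following data.
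\begin{itemize}
\item For each vertex $v$, an invariant vector $a_v\in A$.
\item For each edge $e$, an equivariant $R$-linear endomorphism $\Gamma_e$ of $R\otimes A\otimes A$. It acts on $R\otimes\bigotimes_vA$ through the two factors indexed by the ends of $e$.
\item For each vertex $v$, an equivariant map $\psi_v\colon A\to Y_v$. Here $Y_v=\K$, except that either $Y_v=V$ for two vertices, or $Y_v=V\otimes V$ for one vertex.
\end{itemize}
The \emph{value} of the circuit is
\[
\Bigl(\bigotimes_v\psi_v\Bigr)\,\Gamma_{e_m}\cdots\Gamma_{e_1}\Bigl(\bigotimes_va_v\Bigr)\in R\otimes V\otimes V .
\]
All our algorithms come from the next lemma, which is proved in Section \ref{sec:lemmas}.

\begin{lemma}\label{lem:compress}
If the path decomposition has width $p$, then the value of an $A$-circuit can be computed with $\gamma(A)^p\,2^{O(\sqrt p)}(n+m)^{O(1)}$ operations in $R$.
\end{lemma}

\section{Main theorems: directed case}\label{sec:directed}

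Let $G$ be a directed graph with costs $c(e)$, and let $s\ne t$ be vertices. Take an indeterminate $r_e$ for each arc $e$, and one more indeterminate $z$. Let
\[
A=\K\mathbf 0\oplus V_{\rm in}\oplus V_{\rm out}\oplus\K\mathbf 2,
\]
where $V_{\rm in}$, $V_{\rm out}$ are copies of $V$, and $\mathbf 0$, $\mathbf 2$ are invariant vectors. Then $\gamma(A)=\gamma_{\tD}$.

For $\xi\in V$, define an endomorphism ${\rm In}(\xi)$ of $A$ as follows. It sends $\mathbf0$ to $\xi\in V_{\rm in}$, it sends $\eta\in V_{\rm out}$ to $\langle\eta,\xi\rangle\mathbf2$, and it vanishes on $V_{\rm in}$ and on $\mathbf2$. Define ${\rm Out}(\xi)$ by exchanging the roles of $V_{\rm in}$ and $V_{\rm out}$. For an arc $e$, with the factor of its tail written first, put
\[
\Gamma_e=\id+r_ez^{\,nc(e)+1}\bigl({\rm Out}(x)\otimes{\rm In}(y)+{\rm Out}(y)\otimes{\rm In}(x)\bigr).
\]
This map is equivariant, because $\omega$ and $\langle\,,\rangle$ are invariant. Let $a_v=\mathbf0$ for all $v$. Let $\psi_s$ and $\psi_t$ be the projections onto $V_{\rm out}$ and $V_{\rm in}$. For the other vertices, let $\psi_v$ send $\mathbf0$ and $\mathbf2$ to $1$ and vanish on $V_{\rm in}\oplus V_{\rm out}$.

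\begin{proposition}\label{prop:paths}
The value of this circuit is $f\omega$, where
\[
f=\sum_P z^{\,nc(P)+|P|}\prod_{e\in P}r_e
\]
and $P$ runs over the arc sets of the directed simple paths from $s$ to $t$.
\end{proposition}
\begin{proof}
Expanding the product of the $\Gamma_e$ gives one term for each set $P$ of arcs. The term vanishes unless the pair (indegree, outdegree) in $P$ is $(0,1)$ at $s$, is $(1,0)$ at $t$, and is $(0,0)$ or $(1,1)$ elsewhere. In that case $P$ is the disjoint union of a path from $s$ to $t$ and some cycles. The term is then the stated monomial times the tensor obtained by taking one wire for each arc of $P$ and joining the wires at the vertices. Now apply Lemma \ref{lem:wires}.
\end{proof}

\begin{theorem}\label{thm:Dupper}
Problem $(\tD)$ has a randomized algorithm with running time $\gamma_{\tD}^{\,p}\,2^{O(\sqrt p)}(nW)^{O(1)}$.
\end{theorem}
\begin{proof}
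Distinct paths give distinct monomials in $f$. So for $0\le\ell<n$, the coefficient of $z^{nC+\ell}$ in $f$ is a nonzero polynomial in the $r_e$ exactly when there is a path from $s$ to $t$ with $\ell$ arcs and cost $C$. This polynomial has degree less than $n$. Choose $\K$ with $2n\le|\K|\le8n$, and replace the $r_e$ by independent random elements of $\K$. By the Schwartz--Zippel lemma \cite{Schwartz}, a given nonzero coefficient stays nonzero with probability at least $1/2$.

Compute the resulting polynomial in $z$ by Lemma \ref{lem:compress}, with $R=\K[z]/(z^{n^2W+n})$. Fix $s$, do this for each arc $(t,s)$, and inspect the coefficients with $\ell=n-1$.
\end{proof}

We turn to the lower bound, and prepare it for the three problems together. Let $D$ be a directed multigraph, possibly with loops, and let $Z$ be a set of its vertices. Call a set $F$ of arcs \emph{connected} if it is connected after directions and isolated vertices are ignored. We say that $F$ is a \emph{tour of type $X$} if it is connected, every vertex outside $Z$ has indegree and outdegree $1$ in $F$, and every vertex of $Z$ has
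\begin{itemize}
\item indegree and outdegree $1$, when $X=\tD$;
\item total degree $2$, when $X=\tG$;
\item even total degree, possibly $0$, when $X=\tS$.
\end{itemize}
A loop contributes $2$ to the total degree. Tours of type $\tD$ are just directed Hamiltonian cycles.

Let $B$ be a set of $b$ vertices, and let $u,u'$ be two further vertices. A \emph{code of type $X$ on $b$ points} is a finite set $\Sigma$, together with a set $\mathcal L(\sigma)$ of arcs on $B\cup\{u,u'\}$ and a set $\mathcal R(\sigma)$ of arcs on $B$ for each $\sigma\in\Sigma$, subject to two conditions.
\begin{enumerate}
\item[(C1)] The set $\mathcal L(\sigma)$ has exactly one arc at $u$, which leaves $u$, and exactly one arc at $u'$, which enters $u'$.
\item[(C2)] The disjoint union of $\mathcal L(\sigma)$, $\mathcal R(\sigma')$ and the arc $(u',u)$ is a tour of type $X$, with $Z=B$, if and only if $\sigma=\sigma'$.
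\end{enumerate}

The proofs of the next two lemmas are given in Section \ref{sec:lemmas}.

\begin{lemma}\label{lem:codes}
For $X\in\{\tD,\tG,\tS\}$ and all large $b$, there is a code of type $X$ on $b$ points with $|\Sigma|\ge\gamma_X^b/b^{O(1)}$.
\end{lemma}

\begin{lemma}\label{lem:reduction}
Fix a code of type $X$ on $b$ points, and an integer $g\ge1$ with $2^g\le|\Sigma|$. There is a constant $k$ with the following property. From a $3$-CNF formula $\varphi$ and a path decomposition of width $p$ of its primal graph, one can construct in polynomial time a directed graph $D$ without loops or parallel arcs, a set $Z$ of pairwise nonadjacent vertices, and a path decomposition of $D$, such that
\begin{enumerate}
\item the tours of type $X$ in $D$ are in bijection with the satisfying assignments of $\varphi$;
\item each bag has at most $bp/g+k$ vertices in $Z$ and at most $k$ other vertices.
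\end{enumerate}
\end{lemma}

\begin{theorem}\label{thm:Dlower}
Suppose that for some $\varepsilon>0$, the existence of a directed Hamiltonian cycle can be decided in time $(\gamma_{\tD}-\varepsilon)^pn^{O(1)}$. Then for some $\delta>0$, the satisfiability of $3$-CNF formulas can be decided in time $(2-\delta)^p|\varphi|^{O(1)}$.
\end{theorem}
\begin{proof}
We may assume that $\varepsilon<1$. Take the code of Lemma \ref{lem:codes} and put $g=\lfloor\log_2|\Sigma|\rfloor$. If $b$ is large enough, then $(\gamma_{\tD}-\varepsilon)^{b/g}<2$. Apply the given algorithm to the graph of Lemma \ref{lem:reduction}, whose width is at most $bp/g+2k$.
\end{proof}

\section{Main theorems: undirected case}\label{sec:undirected}

In this section $G$ is undirected and $T$ is its set of terminals, with $|T|\ge2$. Problem $(\tG)$ is the case where $T$ contains all vertices.

Replace each edge of $G$ by two parallel copies. Call a set $F$ of edges of the resulting multigraph \emph{feasible} if all its degrees are even and the graph $(T\cup V(F),F)$ is connected. Here $V(F)$ is the set of ends of the edges in $F$. The least cost of a closed walk through $T$ equals the least cost of a feasible set. This follows from Euler's theorem, since two copies can be removed from an edge that is used more than twice.

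To \emph{split off} two half-edges at a vertex $v$ is to detach them from $v$ and attach both to a new vertex. We need the following case of Fleischner's splitting lemma \cite{Fleischner}.

\begin{lemma}\label{lem:split}
Let $H$ be a connected multigraph with even degrees, possibly with loops. Let $h_1,h_2,h$ be distinct half-edges at a vertex $v$. Then at least one of the pairs $\{h_1,h\}$, $\{h_2,h\}$ can be split off so that the graph stays connected.
\end{lemma}
\begin{proof}
After a splitting, every component contains $v$ or the new vertex. Suppose that splitting off $\{h_1,h\}$ separates these two vertices. An Euler circuit of the component of the new vertex gives a trail in $H$ that starts with $h$, ends with $h_1$, and does not meet $v$ in between. If we split off $\{h_2,h\}$ instead, this trail connects the new vertex to $v$.
\end{proof}

Let $A=\K\oplus V\oplus(V\otimes V)$, so that $\gamma(A)=\gamma_{\tS}$. Take indeterminates $r_e$ for the edges $e$ of the doubled graph, and $r'_{e,v}$, $r''_{e,v}$ for each end $v$ of $e$. For $\xi\in V$, let $J_{e,v}(\xi)$ be the endomorphism of $R\otimes A$ that vanishes on $\K$ and acts on the other two summands by
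\[
\eta\longmapsto\eta\otimes\xi,\qquad
\eta\otimes\eta'\longmapsto r'_{e,v}\langle\eta,\xi\rangle\,\eta'+r''_{e,v}\langle\eta',\xi\rangle\,\eta .
\]
For an edge $e$ with ends $v,w$, put
\[
\Gamma_e=\id+r_ez^{c(e)}\bigl(J_{e,v}(x)\otimes J_{e,w}(y)+J_{e,v}(y)\otimes J_{e,w}(x)\bigr).
\]
Let $a_v=\omega$ for $v\in T$, and $a_v=1+\omega$ for $v\notin T$. Fix $s\in T$, and let $\psi_s$ be the projection onto $V\otimes V$. For $v\ne s$, let $\psi_v$ be the identity on $\K$, zero on $V$, and $\langle\,,\rangle$ on $V\otimes V$.

\begin{proposition}\label{prop:walks}
The value of this circuit is $f\omega$ for a polynomial $f$. The coefficient of $z^C$ in $f$ is nonzero if and only if there is a feasible set of cost $C$.
\end{proposition}
\begin{proof}
Expand all sums. A term is specified by a set $F$ of edges, by the set $S\supseteq T$ of vertices at which the summand $\omega$ of $a_v$ is taken, and by a choice between $r'$ and $r''$ each time $J$ acts on $V\otimes V$. The term vanishes unless $V(F)\subseteq S$ and all degrees in $F$ are even. In that case it is a monomial times a tensor formed from one wire for each edge of $F$ and one wire for each vertex of $S$.

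Let $H$ be the graph $(S,F)$ with a loop added at each vertex. Its half-edges are the ends of these wires. A vertex starts by holding the two ends of its loop, and then receives its half-edges of $F$ in order. If it holds one end, it keeps that end and the new one. If it holds two, the new end is joined to one of them, according to the choice made, and the other is kept. Finally the two ends still held are joined, except at $s$.

By Lemma \ref{lem:wires}, the tensor is $\omega$ or $0$. Only ends at a common vertex are ever joined. So if the tensor is $\omega$, then $H$ is connected, which means that $S=T\cup V(F)$ and $F$ is feasible. In particular $F$ determines $S$. Hence distinct nonzero terms have distinct monomials, and they do not cancel.

Conversely, let $F$ be feasible and $S=T\cup V(F)$. Each choice between $r'$ and $r''$ is a choice between two splittings as in Lemma \ref{lem:split}. Make these choices successively so that $H$ stays connected. At the end all degrees are $2$, so $H$ has become a single cycle. Opening it at $s$ gives a single path of wires, and the term is nonzero.
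\end{proof}

\begin{theorem}\label{thm:Uupper}
For $X\in\{\tG,\tS\}$, problem $(X)$ has a randomized algorithm with running time $\gamma_X^{\,p}\,2^{O(\sqrt p)}(nW)^{O(1)}$.
\end{theorem}
\begin{proof}
Let $m$ be the number of edges of the doubled graph. The coefficients of $f$ have degree at most $3m$. Choose $\K$ with $6m\le|\K|\le24m$, and replace all indeterminates except $z$ by independent random elements of $\K$. The lowest nonzero coefficient of $f$ stays nonzero with probability at least $1/2$. Compute the value by Lemma \ref{lem:compress}, with $R=\K[z]/(z^{mW+1})$. This solves $(\tS)$.

If every vertex is a terminal, then the summand $\K$ is never used. So we may take $A=V\oplus(V\otimes V)$, for which $\gamma(A)=\gamma_{\tG}$.
\end{proof}

\begin{theorem}\label{thm:Ulower}
Let $X\in\{\tG,\tS\}$. Suppose that for some $\varepsilon>0$, problem $(X)$ with $W\le2$ can be solved in time $(\gamma_X-\varepsilon)^pn^{O(1)}$. Then for some $\delta>0$, the satisfiability of $3$-CNF formulas can be decided in time $(2-\delta)^p|\varphi|^{O(1)}$.
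\end{theorem}
\begin{proof}
Take $D$ and $Z$ from Lemma \ref{lem:reduction}, for a code of type $X$. We form an undirected graph $G$. Replace each vertex $v\notin Z$ by a path $v^-v^0v^+$, and put $v^-=v^+=v$ for $v\in Z$. Replace each arc $(v,w)$ by the edge $v^+w^-$. Then $G$ has a path decomposition of width at most $bp/g+4k$.

Let $X=\tG$, and give all edges cost $1$. A closed walk that visits all vertices and has cost $|V(G)|$ is a Hamiltonian cycle. Such a cycle uses both edges at each $v^0$, and exactly one more edge at each of $v^-$ and $v^+$. So the Hamiltonian cycles of $G$ correspond to the tours of type $\tG$.

Let $X=\tS$. Put $T=V(G)\setminus Z$, and let the cost of an edge be the number of its ends in $T$. This is $1$ or $2$, since no edge joins two vertices of $Z$. The cost of a closed walk is the sum of its degrees at the terminals. So a closed walk through $T$ has cost at least $2|T|$, with equality exactly when it has degree $2$ at every terminal. Such a walk cannot use an edge at $v^0$ twice, because it would then have only two vertices. It therefore uses both edges at $v^0$, and exactly one more edge at each of $v^-$ and $v^+$. Thus it gives a tour of type $\tS$. Conversely, a tour of type $\tS$ gives such a walk by Euler's theorem.

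In both cases the optimal cost tells whether $\varphi$ is satisfiable. Now choose $b$ and $g$ as in the proof of Theorem \ref{thm:Dlower}.
\end{proof}

\section{Proofs of some lemmas}\label{sec:lemmas}

It remains to prove Lemmas \ref{lem:compress}, \ref{lem:codes} and \ref{lem:reduction}. The three proofs are independent of each other.

\subsection{Proof of Lemma \ref{lem:compress}}\label{subsec:compress}

We first reduce the number of tensor factors. Give each vertex with $Y_v\ne\K$ a factor of its own. Each of the other vertices occupies an interval of bags. Assign these vertices to at most $p+1$ factors, so that vertices sharing a factor have disjoint intervals. When a factor passes from $v$ to the next vertex $v'$, apply to it the equivariant map $a\mapsto\psi_v(a)\,a_{v'}$. Maps on different factors commute, so the value is unchanged. It now has the form
\[
\Psi\,\Gamma'_L\cdots\Gamma'_1\,\zeta_0,\qquad \zeta_0\in E:=R\otimes A^{\otimes w},\qquad w\le p+3,\quad L\le n+m .
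\]
Here $\zeta_0$ is a product of invariant vectors, each $\Gamma_i'$ is equivariant and acts on at most two factors, and $\Psi\colon E\to R\otimes V\otimes V$ is a product of maps $\psi_v$.

Divide the $w$ factors into at most $\lceil\sqrt w\,\rceil$ blocks of size at most $\lceil\sqrt w\,\rceil$. For a block of size $b$, the module $A^{\otimes b}$ is the direct sum of the modules $V^{\otimes(d_{s_1}+\dots+d_{s_b})}$. Apply Lemma \ref{lem:core} to each summand. This compresses the block to a module of dimension at most $2\gamma(A)^b$. Taking the tensor product over the blocks, we obtain equivariant maps
\[
\alpha\colon E\to R\otimes C,\qquad \beta\colon R\otimes C\to E,\qquad \alpha\beta=\id,
\]
with $\dim C\le2^{\lceil\sqrt w\,\rceil}\gamma(A)^w$. The kernel of $\alpha$ is a direct sum of tensor products, each with a free factor, so it is a free $\K U$-module. If $\zeta\in E$ is invariant, then $\zeta-\beta\alpha\zeta$ is an invariant element of this kernel. Hence
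\begin{equation}\label{eq:error}
\zeta-\beta\alpha\zeta\in NE\qquad\text{for all invariant }\zeta\in E .
\end{equation}

The algorithm computes
\[
\kappa_0=\alpha\zeta_0,\qquad \kappa_i=\alpha\Gamma_i'\beta\,\kappa_{i-1}\quad(1\le i\le L),
\]
and returns $\Psi\beta\kappa_L$. All the $\kappa_i$ are invariant. Put $\zeta_i=\Gamma'_i\zeta_{i-1}$. We claim that $\zeta_i-\beta\kappa_i\in NE$. For $i=0$ this is \eqref{eq:error}. For $i\ge1$ we have
\[
\zeta_i-\beta\kappa_i=\Gamma_i'(\zeta_{i-1}-\beta\kappa_{i-1})+(\id-\beta\alpha)\,\Gamma_i'\beta\kappa_{i-1}.
\]
The first term lies in $NE$ by induction, since $\Gamma_i'$ commutes with $N$. The second lies in $NE$ by \eqref{eq:error}. This proves the claim. By \eqref{eq:norm},
\[
\Psi(NE)\subseteq N(R\otimes V\otimes V)=0 .
\]
So the algorithm returns $\Psi\zeta_L$, which is the value of the circuit.

Finally, $\alpha\Gamma_i'\beta$ acts on at most two blocks and is the identity on the others. Its matrix on these blocks has size $2^{O(\sqrt w)}$. So it can be computed and applied with $2^{O(\sqrt w)}\dim C$ operations. The vector $\kappa_0$ and the map $\Psi\beta$ are products over the blocks, and we handle them one block at a time within the same bound. \qed

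\subsection{Proof of Lemma \ref{lem:codes}}

We start from a family of permutations that is a directed version of the bases of matchings in \cite{CKN}. Let $\tau_i$ be the transposition $(i,i+1)$ of $\{1,\dots,j\}$. For $a\in\{0,1\}^{j-1}$, put
\[
\lambda_a=\tau_1^{a_1}\tau_2^{a_2}\cdots\tau_{j-1}^{a_{j-1}},\qquad
\rho_a=\tau_{j-1}^{1-a_{j-1}}\cdots\tau_2^{1-a_2}\tau_1^{1-a_1}.
\]
We claim that
\begin{equation}\label{eq:perm}
\rho_{a'}\lambda_a\ \text{is a $j$-cycle if and only if}\ a=a'.
\end{equation}
This is clear for $j=1$. For $j\ge2$, write $\rho_{a'}\lambda_a=\rho\,\tau_1^{1-a_1'+a_1}\lambda$, where $\rho$ and $\lambda$ are the remaining parts of the two words. Both fix $1$. If $a_1\ne a_1'$, then the product fixes $1$ and is not a $j$-cycle. If $a_1=a_1'$, then the product is conjugate to $\tau_1\lambda\rho$, which arises from $\lambda\rho$ by inserting $1$ into the cycle containing $2$. So it is a $j$-cycle exactly when $\lambda\rho$, or equivalently $\rho\lambda$, is a single cycle on $\{2,\dots,j\}$. The claim follows by induction.

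Let $B=\{1,\dots,b\}$. A \emph{pattern} is an ordered partition $(P,Q,O,I,M)$ of $B$ with $|O|=|I|=j$, where the sizes of the parts are fixed as follows.
\begin{itemize}
\item For $X=\tD$, take $j=\lfloor\sqrt2\,b/\gamma_{\tD}\rfloor$, $M=\emptyset$ and $|P|=\lfloor b/2\rfloor-j$.
\item For $X=\tG$, take $j=\lfloor b/(\sqrt2\,\gamma_{\tG})\rfloor$, $M=\emptyset$ and $|P|=\lfloor b/2\rfloor-j$.
\item For $X=\tS$, take $j=\lfloor b/(\sqrt2\,\gamma_{\tS})\rfloor$ and $|P|=|Q|=\lfloor b/\gamma_{\tS}\rfloor$.
\end{itemize}
For $X=\tG$ and $X=\tS$ we also require every element of $O$ to be smaller than every element of $I$. Then $O\cup I$ determines $O$ and $I$. Let $\Sigma$ be the set of pairs consisting of a pattern and a vector $a\in\{0,1\}^{j-1}$.

To count $\Sigma$, let $\mu_1,\dots,\mu_l$ be fixed positive numbers with sum $\gamma$, and let $b_i=b\mu_i/\gamma+O(1)$ be integers with sum $b$. By Stirling's formula,
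\[
\binom{b}{b_1,\dots,b_l}\mu_1^{b_1}\cdots\mu_l^{b_l}\ge\gamma^b/b^{O(1)}.
\]
Use the weights $(1,1,\sqrt2,\sqrt2)$ for $(P,Q,O,I)$ if $X=\tD$, the weights $(1,1,\sqrt2)$ for $(P,Q,O\cup I)$ if $X=\tG$, and the weights $(1,1,1,\sqrt2)$ for $(P,Q,M,O\cup I)$ if $X=\tS$. In each case the left side equals $2|\Sigma|$. So $|\Sigma|\ge\gamma_X^b/b^{O(1)}$.

Let $\sigma\in\Sigma$, and write $O=\{o_1<\dots<o_j\}$ and $I=\{i_1<\dots<i_j\}$. The set $\mathcal L(\sigma)$ consists of
\begin{itemize}
\item the arcs $(o_h,i_{\lambda_a(h)})$ for $2\le h\le j$;
\item the arc $(u,i_{\lambda_a(1)})$, and the path from $o_1$ to $u'$ that passes through $P$ in increasing order;
\item if $X=\tS$, a loop at each vertex of $Q$.
\end{itemize}
The set $\mathcal R(\sigma)$ consists of
\begin{itemize}
\item the arcs $(i_h,o_{\rho_a(h)})$ for $2\le h\le j$;
\item the path from $i_1$ to $o_{\rho_a(1)}$ that passes through $Q$ in increasing order;
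\item if $X=\tS$, a loop at each vertex of $P$.
\end{itemize}
Condition (C1) is clear. For (C2), let $F$ be the disjoint union of $\mathcal L(\sigma)$, $\mathcal R(\sigma')$ and $(u',u)$, and mark the data of $\sigma'$ with primes. We first show that the two patterns agree if $F$ is a tour.

If $X=\tD$, the indegrees give $P\cup I=P'\cup I'$, and the outdegrees give $P\cup O=P'\cup O'$. Taking the intersection gives $P=P'$, and then $I=I'$ and $O=O'$.

If $X=\tG$, the set $\mathcal L(\sigma)$ has degrees $2,1,0$ on $P$, $O\cup I$, $Q$. The set $\mathcal R(\sigma')$ has degrees $0,1,2$ on $P'$, $O'\cup I'$, $Q'$. All sums are $2$, so the patterns agree.

If $X=\tS$, the parities of the degrees give $O\cup I=O'\cup I'$. At a vertex of $Q$, the set $\mathcal L(\sigma)$ has only a loop. Since $F$ is connected, $\mathcal R(\sigma')$ has an arc there that is not a loop. The vertex is not in $O'\cup I'$, so it lies in $Q'$. Thus $Q\subseteq Q'$, and in the same way $P'\subseteq P$. The sizes are fixed, so the patterns agree.

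Now suppose that the patterns agree. Then $F$ satisfies the degree conditions. Apart from the loops, it is a disjoint union of directed cycles, one for each cycle of $\rho_{a'}\lambda_a$. The loops are attached to these cycles. By \eqref{eq:perm}, $F$ is connected exactly when $a=a'$. \qed

\subsection{Proof of Lemma \ref{lem:reduction}}

We may assume that $\varphi$ has at least one variable and no empty clause. Identify $\{0,1\}^g$ with a subset of $\Sigma$.

\smallskip\noindent\emph{Step 1: a sequence of constraints.}
Assign the variables of $\varphi$ to $p+1$ slots, so that variables in a common bag have different slots. Group the slots into $h=\lceil(p+1)/g\rceil$ registers of $g$ bits. Start with all registers zero, and go through the bags in order. When a variable first appears, overwrite its slot with an arbitrary bit. When the variables of a clause first lie in a common bag, test the clause on the registers involved. At the end, discard each register.

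Each of these operations touches at most three registers. For each register that it touches and does not discard, introduce a new \emph{unknown}, with values in $\{0,1\}^g$, for the content after the operation. The operation becomes a constraint on the old and new unknowns. We obtain constraints $K_1,\dots,K_L$ with the following properties.
\begin{itemize}
\item Each constraint has at most six unknowns and is given by a nonempty list of allowed tuples.
\item Each unknown occurs in exactly two constraints. It is an \emph{output} of the earlier one and an \emph{input} of the later one.
\item For each $i$, at most $h+6$ unknowns are an output of some $K_{i'}$ with $i'\le i$ and an input of some $K_{i''}$ with $i''\ge i$. We call them \emph{active} at $i$.
\item The solutions are in bijection with the satisfying assignments of $\varphi$.
\end{itemize}

\smallskip\noindent\emph{Step 2: the graph.}
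For each unknown $\chi$ take a copy $B_\chi$ of $B$, and let $Z$ be the union of these sets. Consider a constraint with outputs $\chi_1,\dots,\chi_l$ and with $q$ allowed tuples. Create vertices
\[
u_0,\ u_1,\ \dots,\ u_{l+1}=w_0,\ w_1,\ \dots,\ w_q .
\]
Add an arc from $w_q$ to the vertex $u_0$ of the next constraint, where $K_1$ follows $K_L$.

To each allowed tuple we attach a \emph{bundle} of formal arcs. It consists of the arc $(u_0,u_1)$, of a copy of $\mathcal L(\sigma)$ on $B_{\chi_i}$ with $(u,u')=(u_i,u_{i+1})$ for each output $\chi_i$, and of a copy of $\mathcal R(\sigma)$ on $B_\chi$ for each input $\chi$. In each case $\sigma$ is the value that the tuple gives to the unknown. Different bundles are regarded as disjoint.

Formal arcs are not arcs of $D$. We realize them by an exclusive-or gadget of the usual kind. For each formal arc $e=(v,v')$, create vertices $e^1,e^2,e^3$ and the six arcs
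\[
(v,e^1),\quad(e^3,v'),\quad(e^1,e^2),\quad(e^2,e^1),\quad(e^2,e^3),\quad(e^3,e^2).
\]
If the $i$-th bundle of the constraint is $\{e_1,\dots,e_d\}$, add the \emph{bypass} $(w_{i-1},w_i)$ and the \emph{side arcs}
\[
(w_{i-1},e_1^3),\quad(e_1^1,e_2^3),\quad\dots,\quad(e_{d-1}^1,e_d^3),\quad(e_d^1,w_i).
\]
This defines $D$. It has no loops or parallel arcs, and no arc joins two vertices of $Z$.

Let the $i$-th bag consist of the vertices created for $K_i$, the vertices $u_0$ of $K_1$ and of the constraint after $K_i$, and the sets $B_\chi$ for the unknowns active at $i$. These bags form a path decomposition. The number of vertices created for one constraint is bounded in terms of the code. This proves (2).

\smallskip\noindent\emph{Step 3: the tours.}
Let $F$ be a tour, and let $e=(v,v')$ be a formal arc. The vertices $e^1,e^2,e^3$ lie outside $Z$. The two arcs of $F$ at $e^2$ cannot go to the same neighbour, as they would then form a component of $F$. So there are two cases.
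\begin{itemize}
\item The tour contains the path $v,e^1,e^2,e^3,v'$ and neither of the side arcs at $e$. We say that $e$ is \emph{on}.
\item The tour contains the path $e^3,e^2,e^1$ and both side arcs at $e$, and it contains neither $(v,e^1)$ nor $(e^3,v')$. We say that $e$ is \emph{off}.
\end{itemize}
Consecutive arcs of a bundle share a side arc, so they are all on or all off. By (C1), the only arcs leaving $w_{i-1}$ are the bypass and the first side arc of the $i$-th bundle. So the bypass is used exactly when this bundle is on. In both cases $F$ contains a directed path from $w_{i-1}$ to $w_i$. The only arcs leaving $u_0$ come from the formal arcs $(u_0,u_1)$, and each bundle has one of these. Hence exactly one bundle of each constraint is on. Also, $F$ contains the only arc leaving $w_q$.

Thus $F$ is determined by a choice of one allowed tuple for each constraint. Conversely, any such choice defines a set $F$ of arcs by the rules above, and this set satisfies the degree conditions outside $Z$. It remains to see when it is a tour.

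Let $\sigma_\chi$ and $\sigma'_\chi$ be the values given to $\chi$ by its earlier and its later constraint. Replace the path through each gadget that is on by its formal arc. Then $F$ becomes a cyclic chain of directed paths and of \emph{pieces}, one piece for each unknown. The piece of $\chi$ is the disjoint union of $\mathcal L(\sigma_\chi)$ and $\mathcal R(\sigma'_\chi)$ on $B_\chi$. It is attached to the rest of the chain only at its two vertices $u$ and $u'$.

Suppose that the degree conditions hold on $B_\chi$. Then $u$ and $u'$ are the only vertices of odd degree in the piece, so they lie in the same component of it. Any other component of the piece is also a component of $F$. So $F$ is a tour if and only if each piece, together with the arc $(u',u)$, is a tour. By (C2), this holds exactly when $\sigma_\chi=\sigma'_\chi$ for all $\chi$, that is, when the chosen tuples form a solution. This proves (1). \qed

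\section{Applications}

In this section we apply the circuits above to some related problems. The input again includes a path decomposition of width $p$.

\begin{corollary}
Given a directed graph and integers $\ell$ and $C$, one can decide whether there is a simple path, or a simple cycle, with $\ell$ arcs and cost $C$ in randomized time $(2+2\sqrt2)^p\,2^{O(\sqrt p)}(nW)^{O(1)}$. In particular, the directed longest path and longest cycle problems have base $2+2\sqrt2+\varepsilon$ for every $\varepsilon>0$. A base below $2+2\sqrt2$ for either would refute the primal pathwidth SETH.
\end{corollary}
\begin{proof}
Run the algorithm in the proof of Theorem \ref{thm:Dupper} for all pairs $s,t$, and inspect the appropriate coefficient. For a cycle, take the pairs for which $(t,s)$ is an arc. The lower bound for cycles follows from Theorem \ref{thm:Dlower}. For paths, split one vertex into a source and a sink. This turns Hamiltonian cycles into Hamiltonian paths and increases the width by at most one.
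\end{proof}

In the \emph{general routing problem}, a closed walk in an undirected graph has to visit given vertices and traverse given edges. The rural postman problem is a special case.

\begin{corollary}
The general routing problem has a randomized algorithm with running time $(3+\sqrt2)^p\,2^{O(\sqrt p)}(nW)^{O(1)}$. A smaller base would refute the primal pathwidth SETH.
\end{corollary}
\begin{proof}
Declare the ends of the required edges to be terminals. For one of the two copies $e$ of each required edge, omit the summand $\id$ from $\Gamma_e$. The proof of Proposition \ref{prop:walks} then applies to the feasible sets that contain these copies. The lower bound holds because $(\tS)$ is a special case.
\end{proof}

For counting modulo $2$, the algorithm is deterministic and the reduction can be reversed.

\begin{corollary}
The parity of the number of directed Hamiltonian cycles can be computed deterministically in time $(2+2\sqrt2)^p\,2^{O(\sqrt p)}n^{O(1)}$. It can be computed with a smaller base if and only if the parity of the number of satisfying assignments of a $3$-CNF formula can be computed in time $(2-\delta)^p|\varphi|^{O(1)}$ for some $\delta>0$.
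\end{corollary}
\begin{proof}
In the circuit of Section \ref{sec:directed}, put $z=1$ and $r_e=1$, and let $\psi_v(\mathbf0)=0$ for all $v$. The coefficient of $x\otimes y$ in its value is then the parity of the number of Hamiltonian paths from $s$ to $t$. Summing over the arcs $(t,s)$, for a fixed $s$, gives the first assertion. Since Lemma \ref{lem:reduction} provides a bijection, the proof of Theorem \ref{thm:Dlower} gives the ``only if'' part.

For the converse, run the computation of Section \ref{subsec:compress} with blocks of a constant size $b$. All its matrices have entries $0$ and $1$, and each acts on at most two blocks. Introduce an unknown for the basis index of each block at the start, and a new one after each matrix that acts on the block. Require the corresponding entries of the initial vectors, of the matrices and of the final maps to be $1$. The parity of the number of solutions is the desired coefficient.

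Encode each index by $\lceil\log_2(2\gamma_{\tD}^{\,b})\rceil$ bits. Express each constraint by a $3$-CNF formula of constant size whose auxiliary variables are uniquely determined. Taking the current indices of all blocks in each bag, we get a path decomposition of width at most $(\log_2\gamma_{\tD}+2/b)\,p+O(1)$. For large $b$ we have $(2-\delta)^{\log_2\gamma_{\tD}+2/b}<\gamma_{\tD}$.
\end{proof}

\end{document}
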